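\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\renewcommand\SS{\mathbb{S}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Legendrian fields without closed orbits]{Divergence-free Legendrian fields on the $3$-sphere without closed orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold asked whether the Seifert conjecture can fail for divergence-free vector fields on the $3$-sphere that are tangent to a contact structure. We show that it fails in the $C^1$ category. We construct a non-vanishing divergence-free field of class $C^1$ without closed orbits that is tangent to a $C^1$ contact structure isotopic to the standard one. We also obtain a $C^1$ field without closed orbits that is tangent to the standard contact structure itself and preserves a continuous volume form. Both come from a Legendrian plug. The mirror-image construction used in classical plugs reverses the sign of a contact structure. We replace it by two Hamiltonian systems, one convex and one concave in the momentum, which trap a Denjoy continuum and have exactly the same scattering map. Finally, we prove that such a matching is impossible for autonomous mechanical Hamiltonians, which accounts for the low regularity of the construction.
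\end{abstract}
\maketitle

\section{Introduction}

A vector field on a contact $3$-manifold is \emph{Legendrian} if it is tangent to the contact planes. Divergence-free Legendrian fields arise in at least two physical settings. The motion of a charge on a surface at a fixed speed is a volume preserving flow on the unit tangent bundle, tangent to the contact structure whose planes project onto the direction of motion. Moreover, Bode and Peralta-Salas~\cite{BP} identified the null electromagnetic fields of Hopf type with certain pairs of divergence-free Legendrian fields on the unit sphere $\SS^3\subset\mathbb C^2$, endowed with its standard contact structure $\xi_0$ and volume form $\mu_0$. They used this correspondence to realize every link type by closed orbits of such a field. In this article we study the opposite question, namely whether closed orbits have to exist at all.

\subsection{Arnold's question}
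Seifert~\cite{Seifert} proved that a vector field on $\SS^3$ close to the Hopf field has a closed orbit. The assertion that every non-vanishing field on $\SS^3$ has one became known as the Seifert conjecture. Motivated by magnetic flows, Arnold asked whether it has a counterexample among the divergence-free fields that are Legendrian for some contact structure on $\SS^3$, possibly the standard one~\cite[Problem 1994-13]{Arnold}. The question is recalled in~\cite{BP} as a motivation for the study of these fields.

The topology of the manifold matters, since the horocycle flow of a closed hyperbolic surface is a magnetic flow without closed orbits~\cite{Hedlund}. On the sphere there are reasons to expect closed orbits. Reeb fields always have them~\cite{Hofer}. The Legendrian condition says that a plane field turns monotonically with respect to the linearized flow (see Pia~\cite{Pia}), and a uniform turning of the linearized flow is what bounds the periods in the existence theorem of Ginzburg and G\"urel for slow charges~\cite{GG2}. We refer to~\cite{ABM} for the present state of the magnetic problem.

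\subsection{Plugs and the contact condition}
Without the Legendrian condition, counterexamples to the Seifert conjecture were found by Schweitzer~\cite{Schweitzer} in class $C^1$, by Harrison~\cite{Harrison} in class $C^2$ and by K.~Kuperberg~\cite{KK} in class $C^\infty$. G.~Kuperberg~\cite{GK} constructed a divergence-free one of class $C^1$, and Ginzburg and G\"urel~\cite{GG1} a Hamiltonian one on a $C^2$ hypersurface of $\RR^4$. We are not aware of any earlier Legendrian counterexample, even without the volume condition.

All these examples use plugs. A plug is a modification of a flow box that traps some orbit and lets every orbit that crosses it leave where it would have left before. The second property comes from Wilson's device~\cite{Wilson} of following one half of the plug by its mirror image. Geometric constraints can rule out plugs altogether, as happens for Reeb fields and for steady Euler flows~\cite{PRT}. In our case the difficulty is that the mirror image of a positive contact structure is negative.

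We therefore need two halves that twist in opposite directions and nevertheless have the same entry--exit map. Our model is the saddle $y^2-x^2$ with a reflecting wall at $x=0$. Its transit time at energy $E$ is, to leading order, a multiple of $-\log|E|$. This is even in $E$, and hence is shared by the mirror image of the system. We soften the wall, and let the exponent of the saddle tend to zero so slowly that evenness can be restored exactly by a correction with small second derivatives. We then superpose these models along a Denjoy Cantor set.

The use of a Denjoy continuum in an immersed punctured torus is due to Schweitzer. The idea of driving the flux through its gaps by a Hamiltonian comes from~\cite{GK,GG1}. The expression of transit times as Abel integrals is classical~\cite[\S12]{LL}. What is new here is the matching of the two halves.

\subsection{Statements of the theorems}
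A \emph{$C^1$ contact structure} is a plane field that is locally the kernel of a $1$-form $\alpha$ of class $C^1$ with $\alpha\wedge d\alpha$ nowhere zero. Our first result answers Arnold's question in the regularity class of the examples of Schweitzer and G.~Kuperberg.

\begin{theorem}\label{T1}
There is a non-vanishing vector field $X$ of class $C^1$ on $\SS^3$ that preserves $\mu_0$, is tangent to a $C^1$ contact structure $\xi$, and has no closed orbits. Moreover, a $C^1$ diffeomorphism isotopic to the identity takes $\xi$ to $\xi_0$.
\end{theorem}

Transporting $X$ by a $C^1$ diffeomorphism would in general destroy the differentiability of its direction. In our construction it does not, and we obtain a counterexample for the standard contact structure.

\begin{theorem}\label{T2}
There is a non-vanishing vector field $Y$ of class $C^1$ on $\SS^3$ that is tangent to $\xi_0$, has no closed orbits, and preserves a volume form $\lambda\mu_0$ with $\lambda$ continuous and positive. In particular, $\lambda Y$ is a continuous, uniquely integrable, divergence-free Legendrian field on $(\SS^3,\xi_0,\mu_0)$ without closed orbits.
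\end{theorem}

\begin{remark}
All these objects are smooth outside a finite union of Denjoy continua. However, we do not obtain a $C^1$ field that is tangent to a smooth contact structure and at the same time preserves a smooth volume form. In particular, we do not settle Arnold's question for smooth fields, nor for the analytic fields that come from Maxwell's equations. Section~\ref{S:final} describes the obstacle.
\end{remark}

Both theorems follow from a result on opening closed orbits. We say that a closed orbit of a Legendrian field is \emph{twisted} if it has a point $z$ such that the linearized flow takes the contact plane at $z$ to a contact plane at three distinct positive times smaller than the minimal period.

\begin{theorem}\label{T3}
Let $Q$ be a closed $3$-manifold with a smooth volume form and a smooth contact structure. Let $X_0$ be a smooth, non-vanishing, divergence-free Legendrian field on $Q$ with finitely many closed orbits, all of them twisted. Then the conclusions of Theorems~\ref{T1} and~\ref{T2} hold on $Q$, with fields that agree with $X_0$ outside arbitrarily thin flow boxes around arcs of the closed orbits.
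\end{theorem}

\subsection{Organization of the paper}
In Section~\ref{S:ham} we describe Legendrian fields by Hamiltonians, introduce the Denjoy set and state the main technical result, Proposition~\ref{P:main}. The local model is constructed in Section~\ref{S:kernel}, and Proposition~\ref{P:main} is proved in Section~\ref{S:match}. In Section~\ref{S:plug} we assemble the plug and prove the three theorems. Section~\ref{S:final} contains some remarks on regularity.

\section{Legendrian fields and Hamiltonians}\label{S:ham}

\subsection{Convex and concave Hamiltonians}
A function $H(t,x,y)$ on $\RR^3$ defines
\[
X_H=\pd_t+H_y\pd_x-H_x\pd_y,\qquad \omega_H=dy\wedge dx-dH\wedge dt,\qquad \alpha_H=dx-H_y\,dt .
\]
These objects only involve $H_x$ and $H_y$. The field $X_H$ spans the kernel of the closed form $\omega_H$ and is tangent to $\ker\alpha_H$. The form $\alpha_H$ is contact where $H_{yy}\neq0$, and the sign of the contact structure is determined by that of $H_{yy}$.

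For the Hamiltonians $H=\pm y^2-x$ we use the coordinates $(s,e,y)$, where
\[
s:=t-y,\qquad e:=\pm y^2-x .
\]
In these coordinates
\begin{equation}\label{eq:triv}
X_H=\pd_y,\qquad \omega_H=ds\wedge de,\qquad \alpha_H=-(de\pm2y\,ds).
\end{equation}

\subsection{A sparse Denjoy set}
For $0<u\leq\exp(-1)$ we set
\[
N(u):=\exp\sqrt{\log(1/u)},\qquad \delta:=1/\log N,\qquad M:=N^{1/2},\qquad w:=N^{3/2},
\]
and we extend these functions as constants for larger $u$. Any product $g$ of powers of $N$ and $\delta$ varies slowly. That is, for all $\kappa>0$ and $k\geq1$,
\begin{equation}\label{eq:slow}
g(u')\lesssim g(u)\max(u/u',u'/u)^\kappa,\qquad |(u\pd_u)^kg|\lesssim\delta g ,
\end{equation}
the second estimate being for small $u$. As usual, $\lesssim$ and $\asymp$ denote inequalities up to constants.

We follow Denjoy's construction~\cite{Denjoy}. Let $\gamma=(\sqrt5-1)/2$, let $\tau_n$ be the fractional part of $n\gamma$, and put $\ell_n:=\exp(-\log^2(|n|+2))$. Let $K$ and $K'$ be the closures of the ranges of the functions
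\[
\tau\mapsto\sum_{n\neq0,\ \tau_n<\tau}\ell_n,\qquad \tau\mapsto\sum_{n\neq0,\ \tau_n<\tau}\ell_{n+1},\qquad \tau\in[0,1].
\]
They are Cantor sets of measure zero contained in $[0,L]$, $L:=\sum_n\ell_n$, and their gaps are indexed by $n\neq0$. Let $f:K\to K'$ be the increasing homeomorphism that preserves the indices of the gaps. Let $m$ be the probability measure on $K$ induced by $d\tau$.

The gap of index $1$ splits $K$ into a lower part $K_1$ and an upper part $K_2$. The gap of index $-1$ splits $K'$ into an upper part $K_1'$ and a lower part $K_2'$. Since $\tau_{n+1}=\tau_n+\gamma$ modulo $1$, a translation takes $K_i'$ onto $K_i$, and it takes $f_*m|_{K_i'}$ to $m|_{K_i}$. The composition of $f$ with these translations is a homeomorphism of $K$, which we call the \emph{return map}. It is semiconjugate to the rotation by $\gamma$, so it has no periodic points.

Fix a smooth function $\sigma:\RR\to[0,1]$ equal to $0$ for $\theta\leq-\frac12$ and to $1$ for $\theta\geq\frac12$. For $p\in K$ we write
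\[
p(\theta):=p+\sigma(\theta)(f(p)-p),\qquad K_\theta:=\{p(\theta):p\in K\}.
\]
A dot will always denote a derivative with respect to $\theta$.

\begin{lemma}\label{L:denjoy}
The following estimates hold uniformly in $\theta$ and $p\in K$.
\begin{enumerate}
\item If $p'\in K$, $u=|p(\theta)-p'(\theta)|>0$ and $k\geq1$, then
\[
|\pd_\theta^k(p(\theta)-p'(\theta))|\lesssim \frac{u}{\delta(u)N(u)} .
\]
\item $m\{p':|p(\theta)-p'(\theta)|\leq u\}\asymp1/N(u)$ for all $u>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $n$-th gap of $K_\theta$ has length comparable to $\ell_n$. We also have $N(\ell_n)=|n|+2$ for $n\neq0$, and
\[
|\ell_{n+1}/\ell_n-1|\lesssim\log(|n|+2)/(|n|+2).
\]
The distance $u$ in (1) is the sum of the lengths of the gaps between the two points, and all these gaps have $|n|+2\gtrsim N(u)$. This proves (1).

For the golden mean, the points $\tau_n$ with $|n|\leq k$ cut the circle into arcs of length $\asymp1/k$. An interval of length $2u$ contains no gap with $|n|+2\leq cN(u)$, for a suitable $c>0$, which gives the upper bound in (2). For small $u$, the gaps with $|n|\geq 2N(u)$ have total length less than $u$, which gives the lower bound.
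\end{proof}

\subsection{Matched Hamiltonians}
We fix once and for all a small number $a>0$ with $8a<\ell_1$ and $\vp_0:=\arctan 4a\leq\pi/20$. Given $\ep>0$, let
\[
\cN:=\{(t,e,y):|y|\leq a,\ e\in I_t\}.
\]
Here $I_t=[-a,L+a]$ for $|\ep t|\leq\frac12$. For $\ep t<-\frac12$, the set $I_t$ is the union of the closed $a$-neighbourhoods of the convex hulls of $K_1$ and $K_2$. For $\ep t>\frac12$ it is defined in the same way from $K_1'$ and $K_2'$.

\begin{proposition}\label{P:main}
For every small enough $\ep>0$ there are functions $H^\pm(t,x,y)$ and closed sets $\Lambda^\pm\subset\cN\cap\{y=0\}$ with the following properties.
\begin{enumerate}
\item $H^\pm$ is smooth outside $\Lambda^\pm$, and $H^\pm=e=\pm y^2-x$ outside $\cN$.
\item $H^\pm_x$, $H^\pm_y$ and $X_{H^\pm}(H^\pm_y)$ are of class $C^1$ on $\RR^3$, and $\pm H^\pm_{yy}\geq1$.
\item $H^\pm_x<0$ outside $\Lambda^\pm$. The set $\Lambda^\pm$ is the disjoint union of orbits $t\mapsto(t,x_p^\pm(\ep t),0)$ of $X_{H^\pm}$, indexed by $p\in K$.
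\item There is a diffeomorphism $h:\RR^3\setminus\Lambda^+\to\RR^3\setminus\Lambda^-$ that preserves $t$ and takes $X_{H^+}$ to $X_{H^-}$. In the coordinates $(t,e,y)$ it is the identity outside $\cN$.
\item For $\ep t<-\frac12$ and for $\ep t>\frac12$, the functions $H^\pm-e$ and the map $h$ do not depend on $t$. The translation in $e$ that takes $K_i'$ to $K_i$ identifies them on the corresponding parts of $\cN$, and the induced identification of the orbits in $\Lambda^\pm$ is the return map.
\end{enumerate}
\end{proposition}

\section{A model with even transit time}\label{S:kernel}

We shall describe a Hamiltonian by giving the position $x$ as a function of $q=y^2$ and of the energy $E$. If $x=G(q,E)$ and $D_0:=-G_E>0$, then the time element along an orbit is $D_0\,dy$. Transit times thus depend linearly on $G$, which will allow us to superpose models. The Hamiltonian has the mechanical form $y^2-V(x)$ when $PG=0$, where
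\[
P:=\pd_q+\pd_E .
\]
In this section we write $r_0:=q+|E|$, and $\delta$ and $w$ are evaluated at $r_0$ unless otherwise indicated.

\begin{definition}
A \emph{kernel} is a continuous, compactly supported function $\Gamma(q,E)$ on $\{q\geq0\}$ that is smooth outside the origin, and whose derivatives of each order $k\geq0$ satisfy
\[
|\pd^k\Gamma|\leq C_k\,\delta^{-C_k}\,w\,r_0^{1/2-k}.
\]
\end{definition}

\begin{lemma}\label{L:kernel}
There is a kernel $G$, supported in $\{q\leq a^2,\ |E|\leq a^2\}$, such that
\[
\bar G(y^2,E):=\frac1y\int_0^y\big[G(y'^2,E)+G(y'^2,-E)\big]\,dy'
\]
is also a kernel supported in that set, and $|\bar G_E|\lesssim wr_0^{-1/2}$. Moreover, the following holds near the origin, with $D_0=-G_E$.
\begin{enumerate}
\item $D_0\gtrsim\delta wr_0^{-1/2}$. If $q\geq2|E|$, then $D_0\gtrsim wr_0^{-1/2}$.
\item We have
\begin{equation}\label{eq:cone}
\begin{aligned}
|PG|&\lesssim\delta D_0, & q|P^2G|&\lesssim\delta^{3/4}D_0,\\
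q|PG_E|&\lesssim\delta^{-1/4}D_0,\qquad & q|G_{EE}|&\lesssim\delta^{-5/4}D_0 .
\end{aligned}
\end{equation}
\item If $|E|\geq4q$, then $PG=0$ and $q|G_{EE}|\lesssim D_0$.
\end{enumerate}
\end{lemma}

The fact that $\bar G$ vanishes for large $q$ implies that the transit time $\int D_0\,dy$ is an even function of $E$.

\begin{proof}
\emph{Step 1: the profile.} Let $F(v):=\int_0^v\rho$, where
\[
\rho(v):=w(v)v^{-1/2}\quad(v>0),\qquad \rho(v):=\delta(|v|)w(|v|)|v|^{-1/2}\quad(v<0).
\]
We put $v:=q-E$ and smooth $F(v)$ along the half-line $q=E>0$. Take a cutoff $\chi$ supported in $(\frac12,\frac32)$ and equal to $1$ on $[\frac34,\frac54]$. Take also $\psi\geq0$ supported in $[-1,1]$, with $\int\psi=1$ and $|\psi'|\lesssim\psi^{3/4}$ (for instance, the fourth power of a bump function). Set $b:=\delta(E)E\chi(q/E)$ for $E>0$ and $b:=0$ for $E\leq0$, and define
\[
G_1(q,E):=\int F(v+ub)\,\psi(u)\,du .
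\]
On a small punctured neighbourhood of the origin $G_1$ is smooth and satisfies the bounds of a kernel. We check (1)--(3) for $G_1$.

We call $\{|q-E|\leq E/4\}$ the \emph{core}. Outside the core we have $|v|\asymp r_0$, and
\begin{equation}\label{eq:off}
|\pd^kF(v)|\lesssim\rho(v)r_0^{1-k},\qquad |\pd^k(G_1-F(v))|\lesssim\delta\rho(v)r_0^{1-k}.
\end{equation}
Since $PF(v)=0$, and $G_1=F(v)$ for $|E|\geq 4q$, this gives (1)--(3) there.

In the core, $b=\delta(E)E$, so $b'=O(\delta)$ and $b''=O(\delta/E)$. Write $\langle g\rangle:=\int_{-1}^1\rho(v+ub)g(u)\,du$. Integration by parts gives
\begin{gather*}
\pd_qG_1=\langle\psi\rangle,\qquad PG_1=b'\langle u\psi\rangle,\qquad \pd_q^2G_1=-b^{-1}\langle\psi'\rangle,\\
\pd_qPG_1=-b'b^{-1}\langle(u\psi)'\rangle,\qquad P^2G_1=b''\langle u\psi\rangle-b'^2b^{-1}\langle(u^2\psi)'\rangle .
\end{gather*}
As $\pd_E=P-\pd_q$, we get $D_0\asymp\langle\psi\rangle$. Let $u_1:=|v|+b$. Since $\delta(b)\asymp\delta$, we have
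\[
\langle1\rangle\lesssim w(u_1)u_1^{-1/2},\qquad \langle\psi\rangle\gtrsim\delta\,w(u_1)u_1^{-1/2}.
\]
The second bound gives (1). By H\"older's inequality,
\[
\langle|\psi'|\rangle\lesssim\langle\psi\rangle^{3/4}\langle1\rangle^{1/4}\lesssim\delta^{-1/4}\langle\psi\rangle ,
\]
and~\eqref{eq:cone} follows.

\emph{Step 2: the defect.} Let $\chi_0$ be an even cutoff, equal to $1$ near $0$, whose support is small and contained in $[-a^2,a^2]$. Put $G_2:=\chi_0(q)\chi_0(E)G_1$ and
\[
\Theta(E):=\int_0^\infty\big[G_2(y^2,E)+G_2(y^2,-E)\big]\,dy .
\]
This function is even, continuous, and smooth for $E\neq0$. We claim that, for small $E>0$ and all $k\geq1$,
\begin{equation}\label{eq:defect}
|\Theta^{(k)}(E)|\lesssim\delta(E)w(E)E^{1-k}.
\end{equation}

First consider the contribution of $G_1-F(v)$. We substitute $y=\sqrt E\,z$ and then, for each $u$, $\tilde z^2=z^2+u\delta(E)\chi(z^2)$. The contribution becomes
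\[
\delta(E)\sqrt E\iint F\big(E(\tilde z^2-1)\big)\,j_0\big(\tilde z,u\delta(E)\big)\,u\psi(u)\,d\tilde z\,du ,
\]
where $j_0$ is smooth and has compact support in $\tilde z$. By~\eqref{eq:slow}, the functions $(E\pd_E)^kF(E(\tilde z^2-1))$ are $O(w(E)\sqrt E)$ on that support. Hence this contribution satisfies~\eqref{eq:defect}.

The contribution of $F(v)$ to $\Theta'(E)$ is $T(-E)-T(E)$, where
\[
T(E):=\int_0^\infty\chi_0(y^2)\rho(y^2-E)\,dy=\frac12\int_{-E}^\infty\frac{\chi_0(v+E)\rho(v)}{\sqrt{v+E}}\,dv .
\]
Up to a function that is smooth near $E=0$, the difference $2T(E)-2T(-E)$ equals
\[
\int_0^1\frac{(\delta w)(Ez)}{\sqrt{z(1-z)}}\,dz+\int_0^\infty\chi_0(Ez)\,\frac{w(Ez)-w(E(z+1))}{\sqrt{z(z+1)}}\,dz .
\]
Apply $(E\pd_E)^k$ and use~\eqref{eq:slow}. The first numerator is then $O(z^{-1/4}(\delta w)(E))$, and the second is $O((1+z^{-1/4})\log(1+1/z)(\delta w)(E))$. Both integrals converge, and~\eqref{eq:defect} follows.

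\emph{Step 3: the correction.} Let $\Theta_1:=\chi_0\cdot(\Theta-\Theta(0))$. Then $\Theta_2:=\Theta-\Theta_1$ is smooth, even and compactly supported. Take $\zeta\in C_c^\infty(\frac12,1)$ with $\int\zeta=1$, and set
\[
G:=G_2-\mathbf 1_{E<0}\,\frac{\Theta_1(E)}{\sqrt{|E|}}\,\zeta\Big(\sqrt{q/|E|}\Big)-\frac{\Theta_2(E)}{2a}\,\zeta\big(\sqrt q/a\big).
\]
By construction,
\begin{equation}\label{eq:even}
\int_0^\infty\big[G(y^2,E)+G(y^2,-E)\big]\,dy=0\qquad\text{for all }E .
\end{equation}
The last term of $G$ is smooth and vanishes near the origin. The middle term is supported in $\{E<0,\ |E|/4<q<|E|\}$, where $\rho(v)=wr_0^{-1/2}$. By~\eqref{eq:defect} it obeys the second bound in~\eqref{eq:off}. Hence $G$ is a kernel that satisfies (1)--(3).

\emph{Step 4: the function $\bar G$.} Its support is as stated because of~\eqref{eq:even}. For $q\leq2|E|$ we write
\[
\bar G=\int_0^1\big[G(qz^2,E)+G(qz^2,-E)\big]\,dz ,
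\]
which gives the bounds of a kernel. Outside the core we have $|G_E|\lesssim wr_0^{-1/2}$. In the core $D_0\asymp\pd_qG$, so the integral of $D_0\,dq$ across the core is $O(w\sqrt{|E|})$. Thus $|\bar G_E|\lesssim wr_0^{-1/2}$ for $q\leq2|E|$.

For $q\geq2|E|$ and $y>0$, the bound for $\bar G$ itself is clear. By~\eqref{eq:even},
\[
\pd_E^j(y\bar G)=-\int_y^\infty\pd_E^j\big[G(y'^2,E)+G(y'^2,-E)\big]\,dy' .
\]
The integrand is $O(w(y'^2)y'^{1-2j})$ for $j\geq2$. For $j=1$ it is $O(|E|w(y'^2)y'^{-3})$, by the mean value theorem. Hence $|\pd_E^j\bar G|\lesssim wr_0^{1/2-j}$. The remaining derivatives are estimated from $\pd_y(y\bar G)=G(q,E)+G(q,-E)$.
\end{proof}

\section{Matched Hamiltonians: proof of Proposition~\ref{P:main}}\label{S:match}

\subsection{Superposition along the Cantor set}
We work with points $z=(\theta,y,E)$, where eventually $\theta=\ep t$. We set
\[
\Lambda:=\{y=0,\ E\in K_\theta\},\qquad r:=y^2+\dist(E,K_\theta).
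\]
From now on $N$, $M$, $\delta$ and $w$ are evaluated at $r$ unless otherwise indicated.

Given $z\notin\Lambda$, choose $p_*\in K$ such that $p_*(\theta)$ is a point of $K_\theta$ nearest to $E$. We keep $p_*$ fixed when differentiating at $z$, and we put $\pd_*:=\pd_\theta+\dot p_*\pd_E$. Let $g$ be a function, possibly depending on $p_*$, and let $\beta$ be a product of powers of $r$ and $N$. We write $g=\cO(\beta)$ if for all $i,j,k\geq0$ there is a constant $C$ such that
\[
|\pd_*^k\pd_y^i\pd_E^jg(z)|\leq C\delta^{-C}\beta\,r^{-i/2-j}\qquad\text{whenever }0<r\leq1 .
\]
These estimates can be multiplied. Note that $\delta^{-C}/M\to0$ as $r\to0$, for every $C$.

Write $u:=|p(\theta)-p_*(\theta)|$, so that $y^2+|E-p(\theta)|\asymp r+u$. If $g$ is a product of powers of $N$ and $\delta$, and $\kappa>0$, then Lemma~\ref{L:denjoy}(2) and a dyadic decomposition give
\begin{equation}\label{eq:dyadic}
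\int(r+u)^{-\kappa}g(r+u)\,dm(p)\lesssim r^{-\kappa}g(r)/N(r).
\end{equation}

\begin{lemma}\label{L:super}
Let $\Gamma$ be a kernel, and define
\[
S(\theta,y,E):=\int\Gamma(y^2,E-p(\theta))\,dm(p),\qquad S_p(\theta):=S(\theta,0,p(\theta)).
\]
Then $S$ is continuous, and smooth outside $\Lambda$. All the $\theta$-derivatives of $S_p$ exist and are continuous in $(\theta,p)$. Moreover,
\[
S-S_{p_*}=\cO(M\sqrt r),\qquad \pd_*(S-S_{p_*})=\cO(M\sqrt r/N).
\]
\end{lemma}

\begin{proof}
Put $E':=E-p_*(\theta)$ and $\Delta:=p(\theta)-p_*(\theta)$. Then $\pd_*$ is the $\theta$-derivative at fixed $E'$, and
\[
S-S_{p_*}=\int\big[\Gamma(q,E'-\Delta)-\Gamma(0,-\Delta)\big]\,dm(p).
\]
By Lemma~\ref{L:denjoy}(1), the $\theta$-derivatives of $\Gamma(0,-\Delta)$ are bounded. The claim on $S_p$ follows by dominated convergence.

In the rest of the proof we omit powers of $\delta$. Fix a large constant $C$. If $u\geq Cr$, the mean value theorem bounds the integrand by $rw(u)u^{-1/2}$. Its derivatives of order $k\geq1$ in $(q,E')$ are bounded by $w(u)u^{1/2-k}$. By Lemma~\ref{L:denjoy}(1), one or more derivatives in $\theta$ multiply these bounds by $1/N(u)$. We conclude by~\eqref{eq:dyadic}, since $w/N=M$.

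The points with $u\leq Cr$ have measure $\lesssim1/N(r)$. For them, the derivatives of order $k\geq0$ in $(q,E')$ of both terms are bounded by $w(r)r^{1/2-k}$, and derivatives in $\theta$ gain a factor $1/N(r)$. Finally, $\pd_y=2y\pd_q$ and $|y|\leq\sqrt r$.
\end{proof}

\subsection{The frozen Hamiltonians}
For a small constant $\eta>0$ we define
\[
Z^\pm(\theta,y,E):=\pm y^2-E\pm\eta\int G\big(y^2,\pm(E-p(\theta))\big)\,dm(p),\qquad D^\pm:=-Z^\pm_E .
\]
Let $x_p^\pm(\theta):=Z^\pm(\theta,0,p(\theta))$ and $x_*^\pm:=x^\pm_{p_*}$. By Lemma~\ref{L:super},
\begin{equation}\label{eq:Z}
Z^\pm-x_*^\pm=\cO(M\sqrt r),\qquad \pd_*(Z^\pm-x_*^\pm)=\cO(M\sqrt r/N).
\end{equation}

\begin{lemma}\label{L:frozen}
If $\eta$ is small enough, then $D^\pm\geq\frac12$ outside $\Lambda$. For small $r$,
\begin{equation}\label{eq:lower}
D^\pm\gtrsim\eta\,\delta Mr^{-1/2},\qquad\text{and}\qquad D^\pm\gtrsim\eta M(y^2)/|y|\quad\text{if }y^2\geq4\dist(E,K_\theta).
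\end{equation}
The equation $x=Z^\pm(\theta,y,E)$ defines a continuous function $E=E^\pm(\theta,x,y)$, which is smooth outside the image of $\Lambda$. There $|E^\pm_{yy}\mp2|\leq\frac12$, and $E^\pm_{yy}\to\pm2$ as $r\to0$.
\end{lemma}

\begin{proof}
The reflection $(x,E)\mapsto(-x,-E)$ exchanges the two signs and replaces $K_\theta$ by $-K_\theta$. It therefore suffices to treat $Z=Z^+$. In this proof the constants do not depend on $\eta$.

Fix $r_1>0$ such that (1)--(3) of Lemma~\ref{L:kernel} hold for $r_0\leq r_1$. The points $p$ with $q+|E-p(\theta)|>r_1$ contribute $O(\eta)$ to the derivatives of $Z$ of order one and two in $(q,E)$. The other points contribute positively to $D$. Hence $D\geq\frac12$ for small $\eta$.

Restricting the integral to $u\leq r$, respectively to $u\leq q/4$, we obtain~\eqref{eq:lower} from Lemmas~\ref{L:kernel}(1) and~\ref{L:denjoy}(2). For $y\neq0$ we have $Z(E_1)-Z(E_2)\geq\frac12(E_2-E_1)$ when $E_2>E_1$. By continuity this also holds for $y=0$, so $E^+$ is well defined.

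We claim that, for small $r$, the inequalities~\eqref{eq:cone} hold with $Z$, $D$, $\delta(r)$ in place of $G$, $D_0$, $\delta(r_0)$. The term $q-E$ is affine and is annihilated by $P$. The errors $O(\eta)$ are $O(\delta D)$ by~\eqref{eq:lower}. The points with $|E-p(\theta)|\geq4q$ are covered by Lemma~\ref{L:kernel}(3). For the remaining points $q+|E-p(\theta)|\asymp r$, so we may integrate~\eqref{eq:cone}. This proves the claim.

Let $g:=PZ/D$. Implicit differentiation at fixed $x$ gives
\[
E^+_q=1+g,\qquad E^+_{qq}=\frac{P^2Z+2g\,PZ_E+g^2Z_{EE}}{D}.
\]
Hence $g=O(\delta)$ and $qE^+_{qq}=O(\delta^{3/4})$, so that
\[
E^+_{yy}=2E^+_q+4qE^+_{qq}=2+O(\delta^{3/4}).
\]
This proves the assertions on $E^+_{yy}$ for $r\leq r_2$, with some $r_2>0$ independent of $\eta$. For $r\geq r_2$, the function $Z$ is $O(\eta)$-close to $q-E$ in $C^2$, and they agree for $q\geq a^2$. It is then enough to decrease $\eta$.
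\end{proof}

We now fix $\eta$, and we allow all constants to depend on it.

\subsection{The conjugacy}
By the definition of $\bar G$,
\[
U:=\int_0^y(Z^+-Z^-)\,dy'=\tfrac23y^3+\eta y\int\bar G(y^2,E-p(\theta))\,dm(p).
\]
Since $\bar G$ is a kernel, $U$ is smooth outside $\Lambda$. Moreover $\bar G(0,E)=G(0,E)+G(0,-E)$, so Lemma~\ref{L:super} gives
\begin{equation}\label{eq:U}
U_E=\cO(M),\qquad \pd_*U=y(\dot x_*^+-\dot x_*^-)+\cO(Mr/N).
\end{equation}
The bound on $\bar G_E$ in Lemma~\ref{L:kernel} and~\eqref{eq:dyadic} also yield $|U_E|\lesssim M$, with no loss of powers of $\delta$.

We define $h(\theta,y,E):=(\theta,\tilde y,E)$ on the complement of $\Lambda$ by the equation
\begin{equation}\label{eq:h}
\int_y^{\tilde y}D^-(\theta,y',E)\,dy'=-U_E(\theta,y,E).
\end{equation}
If $E\notin K_\theta$, this says that $\int_0^{\tilde y}D^-=\int_0^yD^+$. For any $E$ and $y>0$ it says that $\int_{\tilde y}^aD^-=\int_y^aD^+$, because $U_E=0$ for $|y|\geq a$, and similarly for $y<0$. When $E\in K_\theta$, the last two integrals diverge at $0$ by~\eqref{eq:lower}.

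Thus~\eqref{eq:h} has a unique solution $\tilde y$ with the sign of $y$. By the implicit function theorem, $h$ is a diffeomorphism of the complement of $\Lambda$. It is the identity where $|y|\geq a$ or $\dist(E,K_\theta)\geq a$.

\begin{lemma}\label{L:h}
We have $r\circ h\asymp r$ and $\tilde y=\cO(\sqrt r)$. Consequently, composition with $h$ preserves the estimates $\cO(\beta)$.
\end{lemma}

\begin{proof}
Let $y>0$ and fix a large constant $C$. If $r$ is small enough, then $M(C^2r)\geq M(r)/2$, and~\eqref{eq:lower} gives
\[
\int_{2\sqrt r}^{C\sqrt r}D^-\,dy'\gtrsim M(r)\log(C/2),
\]
with a constant independent of $C$. For large $C$ this exceeds $|U_E|$. Since $y\leq\sqrt r$, we get $\tilde y\leq C\sqrt r$, and so $r\circ h\lesssim r$. Exchanging the two signs gives the reverse inequality. For $r$ bounded below, both inequalities follow by compactness.

The function $r$ is therefore comparable to $r(z)$ on the whole segment from $z$ to $h(z)$, and the same $p_*$ can be used along it. We now differentiate~\eqref{eq:h} repeatedly. The estimates $U_E=\cO(M)$, $D^-=\cO(M/\sqrt r)$ and $1/D^-=\cO(\sqrt r/M)$, which follow from~\eqref{eq:Z}--\eqref{eq:U}, give $\tilde y=\cO(\sqrt r)$ by induction on the order of the derivative. The last claim follows from the chain rule.
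\end{proof}

The dependence of $h$ on $\theta$ is measured by the function
\[
B:=U_\theta+\int_{\tilde y}^yZ^-_\theta\,dy' .
\]
Indeed, a direct differentiation that uses~\eqref{eq:h} shows that
\begin{equation}\label{eq:exact}
d\Big(U+\int_{\tilde y}^yZ^-\,dy'\Big)=Z^+dy-h^*(Z^-dy)+B\,d\theta .
\end{equation}
Again by~\eqref{eq:h}, we may replace $\pd_\theta$ by $\pd_*$ in the definition of $B$. Then~\eqref{eq:Z}, \eqref{eq:U} and Lemma~\ref{L:h} give
\begin{equation}\label{eq:B}
B=y\,\dot x_*^+-\tilde y\,\dot x_*^-+\cO(r/M),
\end{equation}
where we have used that $M/N=1/M$.

\subsection{The time-dependent Hamiltonians}
We first extend the velocity of the Cantor set to the complement of $\Lambda$. Set
\[
\nu:=\frac{\int\dot p\,k_p\,dm(p)}{\int k_p\,dm(p)},\qquad k_p:=\frac1{y^4+(E-p(\theta))^2}\asymp\frac1{(r+u)^2}.
\]
By Lemma~\ref{L:denjoy} and~\eqref{eq:dyadic}, the denominator is $\cO(r^{-2}/N)$ and is bounded below by a multiple of $r^{-2}/N$. In the same way, $\int(\dot p-\dot p_*)k_p\,dm=\cO(r^{-1}/N^2)$. Hence $\nu=\dot p_*+\cO(r/N)$.

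Let $\chi_1(y,E)$ be a cutoff supported in $[-a,a]\times[-a,L+a]$ and equal to $1$ near $\{0\}\times[0,L]$. We define
\[
A^-:=y\,\chi_1\,(Z^-_\theta+\nu Z^-_E),\qquad A^+:=B+A^-\circ h .
\]
These functions vanish for $|\theta|\geq\frac12$ and outside $[-a,a]\times[-a,L+a]$. We have $Z^-_\theta+\nu Z^-_E=\pd_*Z^-+(\nu-\dot p_*)Z^-_E$. Therefore~\eqref{eq:Z}, \eqref{eq:B} and Lemma~\ref{L:h} give
\begin{equation}\label{eq:A}
A^\pm=y\,\dot x^\pm_*+\cO(r/M).
\end{equation}

So far nothing depends on $\ep$. We now set $\theta=\ep t$, use the change of variables $x=Z^\pm(\theta,y,E)$, and define
\[
H^\pm:=E+\ep A^\pm .
\]
The set $\Lambda^\pm$ is the image of $\Lambda$. Outside $\cN$ we have $e=E$, which gives property~(1).

Since $\omega_{H^\pm}=-d(Z^\pm dy+H^\pm dt)$, the identity~\eqref{eq:exact} and the definition of $A^+$ show that $h^*\omega_{H^-}=\omega_{H^+}$. As $h$ preserves $t$, this proves~(4).

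For $|\theta|\geq\frac12$ we have $A^\pm=0$. The functions $e-E$ and $\tilde y$ then depend only on the distribution of the points $p(\theta)$ within distance $a$ of $E$, and they do so equivariantly under translations. This proves~(5).

It remains to prove (2) and (3). We drop the sign $\pm$ and pass to the coordinates $(\theta,x,y)$. Let $\hat\pd:=\pd_\theta+\dot x_*\pd_x$, which commutes with $\pd_x$ and $\pd_y$. In terms of the old coordinates,
\[
\pd_x=-\frac1D\,\pd_E,\qquad \pd_y|_x=\pd_y+\frac{Z_y}D\,\pd_E,\qquad \hat\pd=\pd_*+\frac{\pd_*(Z-x_*)}{D}\,\pd_E .
\]
By~\eqref{eq:Z} and~\eqref{eq:lower}, these three operators take $\cO(\beta)$ to $\cO(\beta/(M\sqrt r))$, $\cO(\beta/\sqrt r)$ and $\cO(\beta)$, respectively. In addition, $E-p_*=\cO(r)$ and $\hat\pd(E-p_*)=\cO(r/N)$. Together with~\eqref{eq:A}, this yields
\begin{equation}\label{eq:H}
\begin{gathered}
H_x=\cO(\sqrt r/M),\qquad H_y=\ep\dot x_*+\cO(\sqrt r),\\
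\hat\pd H_y=\ep\ddot x_*+\cO(\sqrt r/M),\qquad H_{yy}=E_{yy}+\ep\,\cO(1/M).
\end{gathered}
\end{equation}
In particular $H_{xx}$ and $H_{xy}$ are $\cO(1/M)$. Since $\pd_t=\ep(\hat\pd-\dot x_*\pd_x)$, we also have
\begin{equation}\label{eq:acc}
X_H(H_y)=\ep\hat\pd H_y+(H_y-\ep\dot x_*)H_{xy}-H_xH_{yy}=\ep^2\ddot x_*+\cO(\sqrt r/M).
\end{equation}

By Lemma~\ref{L:super}, the $\theta$-derivatives of $x_p$ are continuous in $(\theta,p)$. It follows from~\eqref{eq:H}, \eqref{eq:acc} and Lemma~\ref{L:frozen} that $H_x$, $H_y$ and $X_H(H_y)$ extend continuously to $\Lambda^\pm$, and so do their gradients in $(t,x,y)$. On the curve indexed by $p$, the limits of the three gradients are
\[
(0,0,0),\qquad(\ep^2\ddot x_p,0,\pm2),\qquad(\ep^3\dddot x_p,0,0).
\]
Since $\Lambda^\pm$ lies in the plane $\{y=0\}$, the three functions are of class $C^1$ on $\RR^3$. For small $\ep$, Lemma~\ref{L:frozen} and~\eqref{eq:H} give $\pm H_{yy}\geq1$. This proves~(2).

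On $\Lambda^\pm$ we have $H_x=0$ and $H_y=\ep\dot x_p$, so the curves $(t,x_p(\ep t),0)$ are orbits. Outside $\Lambda^\pm$ we have $H_x=-(1+\ep A_E)/D$, and $A_E$ is bounded by~\eqref{eq:A}. Hence $H_x<0$ for small $\ep$. This proves (3) and completes the proof of Proposition~\ref{P:main}.

\section{A Legendrian plug: proof of the theorems}\label{S:plug}

\subsection{The plug}
Let $J_i$, $i=1,2$, be the closed $2a$-neighbourhood of the convex hull of $K_i'$. We form a surface $\Sigma$ from the \emph{trunk}
\[
\{(s,e):|\ep s|\leq1,\ -2a\leq e\leq L+2a\}
\]
and two \emph{bands} $[0,l_i]\times J_i$, whose lengths $l_i\asymp1/\ep$ will be fixed in Lemma~\ref{L:embed}. The $i$-th band leaves the right end of the trunk along $J_i$. It is attached to the left end by the translation that takes $K'_i$ to $K_i$. The form $ds\wedge de$ and the frame $(\pd_s,\pd_e)$ are defined on all of $\Sigma$.

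We write the objects of Proposition~\ref{P:main} in the coordinates $(s,e,y)$. By property~(5) they extend along the bands, independently of $s$, to $\Sigma\times[-2a,2a]$. Near the boundary of this manifold they have the form~\eqref{eq:triv}, and $h$ is the identity.

By property~(3), $y$ increases strictly along the orbits outside $\Lambda^\pm$. The flow on $\Lambda^\pm$ is a suspension of the return map. Thus neither flow has closed orbits. By property~(4), the two flows have the same partially defined entry--exit map from $\Sigma\times\{-2a\}$ to $\Sigma\times\{2a\}$.

Some orbit that enters never exits. Otherwise the union of the entering orbits would be open and compact, so it would fill the manifold, which is impossible because $\Lambda^\pm$ is invariant.

We now consider
\[
\mathcal P:=\Sigma\times[-\vp_0,\pi+\vp_0],\qquad \xi_{\mathcal P}:=\ker(\cos\vp\,de-\sin\vp\,ds).
\]
On $|\vp|\leq\vp_0$ we place the system $H^-$, by means of $2y=\tan\vp$. On $|\vp-\pi|\leq\vp_0$ we place the system $H^+$, by means of $2y=-\tan\vp$. By~\eqref{eq:triv}, near the boundary of both pieces the $2$-form is $ds\wedge de$ and the contact structure is $\xi_{\mathcal P}$. We extend them in this way to the rest of $\mathcal P$.

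We obtain a closed non-vanishing $2$-form $\omega$ of class $C^1$, and a $C^1$ contact structure $\xi$ that contains $\ker\omega$. We orient $\ker\omega$ so that $\vp$ is non-decreasing along its leaves. The second piece is then traversed backwards, so it undoes the entry--exit map of the first. We have proved the first three items of the following statement.

\begin{proposition}\label{P:plug}
Near $\pd\mathcal P$ we have $\omega=ds\wedge de$ and $\xi=\xi_{\mathcal P}$. Moreover:
\begin{enumerate}
\item $\ker\omega$ has no closed leaves.
\item A leaf that enters at $(z,-\vp_0)$ either stays in $\mathcal P$ or exits at $(z,\pi+\vp_0)$.
\item The leaf that enters at some point $(z_0,-\vp_0)$ stays in $\mathcal P$.
\item There is a $C^1$ diffeomorphism $\Psi$ of $\mathcal P$, isotopic to the identity relative to a neighbourhood of the boundary, that takes $\xi$ to $\xi_{\mathcal P}$ and $\ker\omega$ to a line field of class $C^1$.
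\end{enumerate}
\end{proposition}

\begin{proof}
For (4), define $\Psi(t,x,y):=(t,x,\pm\frac12H^\pm_y)$ on the two pieces, and let $\Psi$ be the identity elsewhere. By Proposition~\ref{P:main} this is a $C^1$ diffeomorphism, supported in $\cN$ and compatible with the gluing of the bands. Linear interpolation in $y$ gives the isotopy.

The map $\Psi$ pulls $dx\mp2y\,dt$ back to $\alpha_{H^\pm}$. The image of $\ker\omega$ is spanned by
\[
\pd_t\pm2y\,\pd_x\pm\tfrac12\big(X_{H^\pm}(H_y^\pm)\circ\Psi^{-1}\big)\,\pd_y ,
\]
which is of class $C^1$ by Proposition~\ref{P:main}(2).
\end{proof}

\subsection{Embedding the plug}
We endow $\RR^2\times\RR$ with the contact structure $\ker(\cos\vp\,dx_2-\sin\vp\,dx_1)$. The next lemma is a contact version of Schweitzer's immersion of the punctured torus.

\begin{lemma}\label{L:embed}
For small $\ep$ and suitable $l_1,l_2$, there is a contact embedding
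\[
J:(\mathcal P,\xi_{\mathcal P})\to\RR^2\times\big(-\tfrac{11}8\pi,\tfrac{19}8\pi\big)
\]
that is increasing in $\vp$ and covers an immersion $j:\Sigma\to\RR^2$ with
\[
j^*(dx_1\wedge dx_2)=\ep^2\,ds\wedge de .
\]
\end{lemma}

\begin{proof}
Let $c_1$ be the following smooth plane curve, symmetric with respect to the origin. It leaves $(1,0)$ horizontally, with curvature vanishing to infinite order. It turns left by $5\pi/4$ along a convex arc in the sector $0\leq\arg\leq\pi/4$, and then runs along the diagonal through the origin. Finally it turns right by $5\pi/4$ in the opposite sector and arrives horizontally at $(-1,0)$. Let $c_2$ be its reflection in the horizontal axis.

Together with the segment $[-1,1]\times\{0\}$, these curves form an immersed graph with vertices $(\pm1,0)$. Its tangent angle $\vartheta$ is a continuous real function with $|\vartheta|\leq5\pi/4$. The only multiple point is the origin, where the three values of $\vartheta$ are $0$ and $\pm5\pi/4$.

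On the trunk we put $j(s,e):=(\ep s,\ep e)$. We perturb $c_i$ by $O(\ep)$, through vertical translations near its ends, so that it joins the images of the midpoints of the two ends of the $i$-th band. Parametrize it by arc length, and let $\ep l_i$ be its length, $n$ its left unit normal and $\kappa$ its curvature. If $e_i$ is the midpoint of $J_i$, we define on the band
\[
j(s,e):=c_i(\ep s)+u\,n(\ep s),\qquad\text{where}\quad u-\tfrac12\kappa(\ep s)u^2=\ep(e-e_i),\quad u=O(\ep).
\]
Then $j$ is smooth on $\Sigma$ and has Jacobian $\ep^2$. Moreover, $\ep^{-1}dj$ is $O(\ep)$-close to the rotation by $\vartheta$.

Let $J(z,\vp):=(j(z),\vp')$, where $\vp'=\vp+\vartheta+O(\ep)$ is the angle of the vector $dj_z(\cos\vp,\sin\vp)$. This is a contact immersion with the required range, because $\vp_0\leq\pi/20$.

Suppose that $J$ fails to be injective for a sequence $\ep\to0$. Then there are points $z\neq z'$ with
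\[
j(z)=j(z'),\qquad|\vartheta(z)-\vartheta(z')|\leq\pi+2\vp_0+O(\ep).
\]
Since $\pi+2\vp_0<5\pi/4$, along a subsequence $z$ and $z'$ converge to the same point of the abstract graph. But $j$ is injective over a fixed neighbourhood of each point of the graph. Away from the vertices this is the tubular neighbourhood theorem. Near a vertex, the trunk and the bands lie on opposite sides of a vertical line. The upper band bends upwards and the lower one downwards, so the two bands lie on opposite sides of a horizontal line. This contradiction proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
Let $\mu$ be the volume form, and consider a closed orbit of $X_0$. On a thin flow box around an arc of this orbit, choose first integrals $x_1,x_2$ that vanish on the arc and satisfy $i_{X_0}\mu=c\,dx_1\wedge dx_2$ for a constant $c\neq0$. The contact structure is then $\ker(\cos\vp\,dx_2-\sin\vp\,dx_1)$ for some function $\vp$. The contact condition says that $X_0(\vp)\neq0$, and after a reflection we may assume that $X_0(\vp)>0$.

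Since the orbit is twisted, we can choose the arc so that $\vp$ increases along it by an angle in $(3\pi,4\pi)$. A linear change of $(x_1,x_2)$ makes this angle as close to $4\pi$ as we wish. Hence, in the coordinates $(x_1,x_2,\vp)$, the flow box contains $\mathbb D\times[-\frac{11}8\pi,\frac{19}8\pi]$ for a small disk $\mathbb D$ centred at the origin.

We compose $j$ with a translation and a homothety so that $j(\Sigma)\subset\mathbb D$ and $j(z_0)=0$. Then $J$ embeds $\mathcal P$ in the flow box, and the closed orbit passes through $J(z_0,-\vp_0)$. The form $J^*(i_{X_0}\mu)$ is a constant multiple of $ds\wedge de$. We replace it by the same multiple of $\omega$, and we replace $\xi_{\mathcal P}$ by $\xi$. We do this in disjoint boxes for all the closed orbits.

The result is a closed non-vanishing $2$-form $\omega'$ of class $C^1$ on $Q$, and a $C^1$ contact structure that contains its kernel. The field $X$ defined by $i_X\mu=\omega'$ is non-vanishing, divergence-free, Legendrian and of class $C^1$.

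Suppose that $X$ has a closed orbit. By Proposition~\ref{P:plug}(1) it is not contained in a plug. By (2), replacing its passages through the plugs by segments of the old flow produces a closed orbit of $X_0$. The closed orbit of $X$ therefore passes through one of the points $J(z_0,-\vp_0)$, which contradicts (3).

Finally, we extend the maps $\Psi$ by the identity to a $C^1$ diffeomorphism of $Q$. It takes the new contact structure to the original one, which completes the analogue of Theorem~\ref{T1}.

By Proposition~\ref{P:plug}(4), we can write $\Psi_*X=\lambda_1Y$, where $Y$ is a non-vanishing Legendrian field of class $C^1$ and $\lambda_1$ is continuous and positive. The field $Y$ has no closed orbits. Its flow is a time change of a flow that preserves $\Psi_*\mu$, so it preserves the continuous volume form $\lambda\mu:=\lambda_1\Psi_*\mu$. Equivalently, $\lambda Y$ is divergence-free in the sense of distributions. The integral curves of $\lambda Y$ are reparametrized orbits of $Y$, so they are unique. This proves Theorem~\ref{T3}.

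\subsection{Proof of Theorems~\ref{T1} and~\ref{T2}}
It suffices to find a field on $(\SS^3,\xi_0,\mu_0)$ that satisfies the hypotheses of Theorem~\ref{T3}. We use an irrational version of the Legendrian Seifert fields of~\cite[Section~4.2]{BP}.

Let $X_\kappa$ be the generator of the flow $(z_1,z_2)\mapsto(\exp(it)z_1,\exp(i\kappa t)z_2)$. The Hopf field $X_1$ lies in the kernel of the contact form
\[
\alpha_1:=\Real(z_1\,dz_2-z_2\,dz_1),
\]
which is the image of the standard contact form $\alpha_0$ under a rotation. The Hopf flow has period $2\pi$ and multiplies $z_1\,dz_2-z_2\,dz_1$ by $\exp(2it)$. Hence the planes $\ker\alpha_1$ turn by $4\pi$ along each Hopf fibre.

If $\kappa$ is irrational and close to $1$, the only closed orbits of $X_\kappa$ are $\{z_1=0\}$ and $\{z_2=0\}$. The form
\[
\alpha_\kappa:=\alpha_1-\frac{\alpha_1(X_\kappa)}{\alpha_0(X_\kappa)}\,\alpha_0
\]
is a contact form close to $\alpha_1$ that vanishes on $X_\kappa$. By continuity, its kernel turns by more than $3\pi$ along both closed orbits, so they are twisted.

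By Gray's stability theorem~\cite{Geiges}, a smooth diffeomorphism takes $\ker\alpha_\kappa$ to $\xi_0$. The image of $X_\kappa$ preserves a smooth volume form, so a positive multiple of it preserves $\mu_0$. This is the required field $X_0$.

\section{Final remarks on regularity}\label{S:final}

The Hamiltonians of Proposition~\ref{P:main} are asymptotically mechanical near $\Lambda^\pm$. However, our bound for the deviation at scale $r$ is only a power of $\delta(r)=(\log(1/r))^{-1/2}$. The next result shows that the deviation cannot simply be removed.

Let $V^\pm:[-1,1]\to\RR$ be increasing functions of class $C^2$ with $V^\pm(0)=0$. The time that the orbit of $\pm y^2-V^\pm(x)$ with energy $E$ spends in $\{|x|\leq1\}$ is
\[
T^\pm(E)=\int_{\{\pm(E+V^\pm(x))>0\}}\frac{dx}{\sqrt{|E+V^\pm(x)|}} .
\]

\begin{proposition}\label{P:nogo}
If $(V^+)'(0)=0$, then $T^+-T^-$ does not agree almost everywhere near $E=0$ with a H\"older continuous function.
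\end{proposition}

\begin{proof}
Recall that $\int_0^\infty u^{-1/2}(u+c)^{-1}du=\pi c^{-1/2}$ for $c\notin(-\infty,0]$, with the principal branch of the root. By Fubini's theorem, for every $b>0$,
\[
\int_\RR\frac{E\,(T^+-T^-)(E)}{E^2+b^2}\,dE=\pi\int_{-1}^1\Real\Big[(-V^+(x)-ib)^{-1/2}+(V^-(x)-ib)^{-1/2}\Big]dx .
\]
Both terms on the right are non-negative. By Fatou's lemma, the lower limit as $b\to0$ is at least $\pi\int_{-1}^0|V^+(x)|^{-1/2}dx$. This is infinite because $V^+(x)=O(x^2)$.

On the other hand, $T^\pm$ is locally integrable and is $O(|E|^{-1/2})$ at infinity. If $T^+-T^-$ were H\"older continuous near $0$, the left-hand side would therefore remain bounded.
\end{proof}

In coordinates $(t,x,\dot x)$ adapted to a smooth contact structure, the invariant density of $X_H$ is $1/|H_{yy}|$. A smooth invariant density thus makes the system very nearly mechanical at small scales. Proposition~\ref{P:nogo} suggests that a smooth Legendrian plug, if there is one, cannot be close to an autonomous system near its minimal sets. We have not proved this. Whether every smooth, non-vanishing, divergence-free Legendrian field on $\SS^3$ has a closed orbit remains open.

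\end{document}
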